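\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{oss}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{coroll}{Corollary}

\newcommand{\pro}{\mathbb{P}_1}
\newcommand{\po}{\mathbb{P}_1(K)}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\dip}{\delta_{\p}}
\newcommand{\Np}{\mathrm{N}\p}
\newcommand{\E}{\mathbb{E}}

\title{A subquadratic bound for finite orbits\\ of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Fix a number field $K$, and let $\phi\in K(z)$ be a rational function of any degree with good reduction outside a set of $s$ places containing the archimedean ones. We prove that every finite orbit of $\phi$ in $\po$ has length $O_K(s^{4/3}(\log 2s)^{18})$. For orbits of period at most $s^{2/3}(\log 2s)^{-17}$ we obtain the bound $(1+o(1))s\log s$. This has the optimal order over every $K$ and is asymptotically exact over $\mathbb{Q}$.
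\end{abstract}

\section*{Introduction}

Let $K$ be a number field of degree $D$, and let $\Phi\colon\pro\to\pro$ be the map given by a non-constant function $\phi\in K(z)$. A finite orbit of $\Phi$ in $\po$ consists of $m\geq0$ non-periodic points, its \emph{tail}, followed by a \emph{cycle} of $n\geq1$ points. We call $n$ the \emph{period} and $m+n$ the \emph{length} of the orbit. The map has \emph{good reduction} at a prime ideal $\p$ if it is given by two binary forms of equal degree with $\p$-integral coefficients and with resultant a $\p$-unit. Throughout, $S$ is a finite set of places of $K$ that includes the archimedean ones. We look for bounds on the length in terms of $s=|S|$ which hold for all maps with good reduction outside $S$, whatever their degree.

For polynomials this problem was treated by Narkiewicz \cite{N} and by Narkiewicz and Pezda \cite{NP}. For rational maps, Morton and Silverman \cite{MS1} bounded the period by $[12(s+1)\log(5(s+1))]^{4D}$. Canci \cite{C} bounded the whole length by
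\[\left[e^{10^{12}}(s+1)^8(\log(5(s+1)))^8\right]^{s},\]
and Canci and Paladino \cite{CP} lowered this to
\begin{equation}\label{cp}
\max\left\{(2^{16s-8}+3)[12s\log(5s)]^{D},\ [12(s+2)\log(5s+5)]^{4D}\right\}.
\end{equation}
Troncoso \cite{T} showed that a map with at least four rational periodic points has at most $4\cdot2^{16s}$ rational tail points; see also \cite{CTV}. These estimates for tails count solutions of unit equations, and they are exponential in $s$ even over $\mathbb{Q}$. Benedetto \cite{B} for polynomials, and Yap \cite{Y} for rational maps, bounded the number of all rational preperiodic points by $O(s\log s)$, but with a constant depending on the degree of the map.

Our main result is the following.

\begin{teo}\label{main}
For every number field $K$ there is a constant $c(K)$ such that every finite orbit in $\po$, for a rational map over $K$ with good reduction outside $S$, has length at most
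\[c(K)\,s^{4/3}(\log 2s)^{18}.\]
Its period is at most $c(K,\epsilon)\,s^{1+\epsilon}$ for every $\epsilon>0$.
\end{teo}

The field enters only through the supply of prime ideals of small norm. The underlying estimate for tails has an absolute constant.

\begin{teo}\label{tail}
There is an absolute constant $c$ with the following property. Let $q$ be the least norm of a prime ideal outside $S$. Consider a finite orbit in $\po$, with $m$ tail points and period $n$, for a rational map over $K$ with good reduction outside $S$. Then either $m\leq q$, or
\[n\leq q+1\qquad\text{and}\qquad m\leq q+c\left(s+n\,s^{1/3}(\log 2s)^{17}\right).\]
\end{teo}

Let $p_s$ be the $s$-th rational prime. Since $q\leq p_s^D$, Theorem \ref{tail} also replaces the factor $2^{16s-8}+3$ in (\ref{cp}) by $O(s^{1/3}(\log 2s)^{17})$, uniformly in $K$.

The proof does not count solutions of unit equations. Once a tail meets its cycle modulo a good prime, the order of contact at least doubles every $n$ steps. This follows from a factorization used by Troncoso \cite{T}. We deduce that large random samples from a long tail, after a few deletions, satisfy no polynomial relation of moderate degree and height. On the other hand, we construct auxiliary polynomials which the product formula forces to vanish on such a sample. One construction is that of Thue, Siegel and Roth, with Hoeffding's inequality used as in \cite{EF}. The other uses the local lemma for subspaces of Ambainis, Kempe and Sattath \cite{AKS}, and produces the exponent $1/3$. We also borrow the pigeonhole step of Runge's method, and the standard decomposition of local distances along nested discs.

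When the period is not too large, Theorem \ref{tail} is sharp.

\begin{coroll}\label{sharp}
Let $\mathcal{M}(K,s)$ be the greatest length of a finite orbit in $\po$ with period at most $s^{2/3}(\log 2s)^{-17}$, over all $S$ of cardinality $s$ and all maps with good reduction outside $S$. For fixed $K$ and $s\to\infty$,
\[(1/D-o(1))\,s\log s\leq\mathcal{M}(K,s)\leq(1+o(1))\,s\log s.\]
Moreover $\mathcal{M}(\mathbb{Q},s)=p_s+O(s)$.
\end{coroll}

We expect the bound $O_K(s\log s)$ to hold with no restriction on the period, but we do not prove this.

\section{Proofs}

Our notation is as follows.
\begin{itemize}
\item[$|\cdot|_v$] the absolute value at the place $v$ which extends a standard one of $\mathbb{Q}$;
\item[$\theta_v$] the weight $[K_v:\mathbb{Q}_v]/D$;
\item[$\varepsilon_v$] equal to $\theta_v$ if $v$ is archimedean and to $0$ otherwise, so that $\sum_v\varepsilon_v=1$;
\item[$\|\cdot\|_v$] the Euclidean norm on $K^2$ if $v$ is archimedean, and the maximum norm otherwise; for $y\in K$ we put $\|y\|_v=\|(y,1)\|_v$;
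\item[$v_\p$] the valuation at $\p$, with value group $\mathbb{Z}$;
\item[$h$] the absolute logarithmic Weil height.
\end{itemize}
Constants implied by $O$ and $\ll$ are absolute unless a dependence is indicated.

For $P=[x:y]$ and $P'=[x':y']$ in $\po$ put
\[\lambda_v(P,P')=\theta_v\log\frac{\|(x,y)\|_v\|(x',y')\|_v}{|xy'-x'y|_v}\in[0,\infty].\]
For a prime ideal write $\lambda_\p=\dip\cdot(\log\Np)/D$. Then $\dip$ is the usual integer-valued logarithmic distance, and it is positive exactly when the two points are congruent modulo $\p$. The product formula and the triangle inequality for the chordal metric give
\begin{gather}
\sum_v\lambda_v(P,P')=h(P)+h(P')+O(1)\qquad(P\neq P'),\label{pf}\\
\lambda_v(P_0,P_k)\geq\min_{1\leq i\leq k}\lambda_v(P_{i-1},P_i)-\varepsilon_v\log k.\label{tri}
\end{gather}
If $\Phi$ has good reduction at $\p$, so do its iterates, and by \cite[Proposition 5.2]{MS2}
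\begin{equation}\label{mono}
\dip(\Phi(P),\Phi(P'))\geq\dip(P,P').
\end{equation}

A \emph{triple} is an ordered set $B=(B_1,B_2,B_3)$ of distinct points of $\po$. Let $z_B$ be the M\"obius map sending it to $(0,1,\infty)$, and put
\[h_B(P)=h(z_B(P)),\qquad\lambda_v^B(P,P')=\lambda_v(z_B(P),z_B(P')).\]
For non-archimedean $v$ and $P\neq P'$ we have
\begin{equation}\label{change}
|\lambda^B_v(P,P')-\lambda_v(P,P')|\leq\sum_{i<j}\lambda_v(B_i,B_j).
\end{equation}
To see this, represent all points by vectors of norm $1$. Then $z_B$ is induced by the $v$-integral linear map $\Gamma P=((B_2\wedge B_3)(P\wedge B_1),(B_2\wedge B_1)(P\wedge B_3))$. The right side of (\ref{change}) equals $-\theta_v\log|\det\Gamma|_v$, and $|\det\Gamma|_v\leq\|\Gamma P\|_v\leq1$.

We shall apply two known theorems.\medskip

\noindent{\bf Theorem A} \cite{MS1} \emph{Let $\Phi$ have degree at least $2$ and good reduction at a prime $\p$ above $p$. The period of a cycle in $\po$ has the form $n_0rp^e$, where $n_0\leq\Np+1$, $r$ divides $\Np-1$, and $e\geq0$.}\medskip

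\noindent{\bf Theorem B} \cite{AKS} \emph{Let $V=V_1\otimes\dots\otimes V_k$ be a tensor product of non-zero finite-dimensional complex vector spaces. Consider finitely many subspaces $W_j=W_j'\otimes\bigotimes_{i\notin I_j}V_i$, where $W_j'\subset\bigotimes_{i\in I_j}V_i$, each of codimension at most $p\dim V$. If each $I_j$ meets at most $d$ of the others and $3p(d+1)\leq1$, then $\bigcap_jW_j\neq0$.}\medskip

This is the symmetric local lemma of \cite{AKS}, whose independence hypothesis holds because dimensions multiply in tensor products. By extension of scalars it also holds over $\mathbb{Q}$.

From now on $\Phi$ has good reduction outside $S$, and $(Q_{-m},\dots,Q_{-1},Q_0,\dots,Q_{n-1})$ is a finite orbit with cycle $(Q_0,\dots,Q_{n-1})$. We put $Q_{i+1}=\Phi(Q_i)$ for all $i\geq-m$. For $-m\leq i\leq-1$ let $Q_i^\circ$ be the point of the cycle whose index is congruent to $i$ modulo $n$, and set
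\[a_i(\p)=\dip(Q_i,Q_i^\circ).\]

\begin{prop}\label{local}
For every $\p\notin S$ the following hold.
\begin{enumerate}
\item[(1)] The sequence $a_i(\p)$ is non-decreasing, and $\dip(Q_i,Q_j)\leq a_i(\p)$ for all $j>i$.
\item[(2)] If $i+n\leq-1$, then $a_{i+n}(\p)\geq2a_i(\p)$.
\item[(3)] If $a_{-1}(\p)>0$, then $n\leq\Np+1$.
\end{enumerate}
\end{prop}

\begin{proof}
Monotonicity follows from (\ref{mono}). As in \cite[Remark 1]{C}, (\ref{tri}) and (\ref{mono}) give $\dip(Q_i,Q_{i+k(j-i)})\geq\dip(Q_i,Q_j)$ for $k\geq1$. Taking for $k$ a large multiple of $n$ proves (1).

Next let $\Psi$ have good reduction at $\p$, and suppose that $\Psi(P)=\Psi(P')$ with $P\neq P'$. We claim that for every $R\in\po$
\begin{equation}\label{gauss}
\dip(\Psi(R),\Psi(P))\geq\dip(R,P)+\dip(R,P').
\end{equation}
Use coordinates of norm $1$ at $\p$. Write $\Psi=[F:G]$ with integral coefficients and unit resultant, and $\Psi(P)=[x:y]$. The form $yF-xG$ is divisible by the primitive linear forms vanishing at $P$ and at $P'$, and the quotient is integral by Gauss's lemma. Evaluating at $R$ gives (\ref{gauss}), because $(F(R),G(R))$ has norm $1$.

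For (2), let $j\equiv i\pmod n$ with $-n\leq j\leq-1$. Apply (\ref{gauss}) with $\Psi=\Phi^n$, $P=Q_i^\circ$, $P'=Q_j$ and $R=Q_i$. Since $\dip(Q_i,Q_j)\geq\min\{a_i(\p),a_j(\p)\}=a_i(\p)$, we obtain (2).

For (3), observe that $\Phi$ preserves $\dip$ on the cycle, by (\ref{mono}) and periodicity. If two points of the cycle were congruent, some $R\neq Q_{n-1}$ in the cycle would therefore be congruent to $Q_{n-1}$, and hence to $Q_{-1}$. Then (\ref{gauss}), with $\Psi=\Phi$, $P=Q_{n-1}$ and $P'=Q_{-1}$, would give $\dip(\Phi(R),Q_0)>\dip(R,Q_{n-1})$, which is impossible. So the cycle injects into the projective line over the residue field.
\end{proof}

The central step is to bound the number of tail points which meet the cycle modulo a good prime. In the next statement and its proof, $s$ may be any large integer with $s\geq|S|$. Note that $D\leq2s$.

\begin{prop}\label{key}
There is an absolute constant $s_0$ with the following property. If $s\geq\max\{s_0,|S|\}$ and $a_i(\p)>0$ for some $\p\notin S$, then
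\[|i|\leq12s+4n\,s^{1/3}(\log s)^{17}.\]
\end{prop}

We argue by contradiction, through five lemmas, taking $s_0$ as large as needed. Put
\[\ell=\log s,\quad t=\lceil s^{1/3}\ell^7\rceil,\quad\tau=120t,\quad n'=\min\{n,s\},\quad L=\left\lceil\max\{s^{1/3}\ell^{17},4s/n'\}\right\rceil.\]
If the conclusion fails, then $m\geq3nL$ and $a_{-3nL}(\p)\geq1$. We assume this, for a fixed $\p$, until the proposition is proved. Let
\[A_0=\{Q_{-2nL+j+kn}\mid 0\leq j<n',\ 0\leq k<L\},\qquad\text{so that}\quad 4s\leq|A_0|=n'L\leq s^2.\]
The $L$ points with a given $j$ form a \emph{string}. By Proposition \ref{local}, along a string the numbers $a_i(\p)$ are at least $2^L$, and each is at least twice the preceding one.

Put $\rho=\sum_{v\notin S}\lambda_v(Q_{-nL-1},Q^\circ_{-nL-1})$. Then $\rho\geq2^L(\log2)/D\geq1$. If $P\in A_0$ and $P'\neq P$ is any point of the orbit, Proposition \ref{local}(1) gives $\sum_{v\notin S}\lambda_v(P,P')\leq\rho$. Thus, by (\ref{change}) and Proposition \ref{local}(2), every triple $B$ in $A_0$ satisfies
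\begin{equation}\label{good}
\sum_{v\notin S}\lambda^B_v(P,P')\leq4\rho,\qquad\sum_{v\notin S}\lambda^B_v(Q_{-1},Q_{-1}^\circ)\geq(2^L-3)\rho.
\end{equation}

We first pass to a subset on which heights are very large and roughly comparable.

\begin{lemma}\label{heights}
There are a set $A\subset A_0$ with $|A|\geq|A_0|/2$ and a number $H\geq2^{L/2}\rho$ such that, for every triple $B$ in $A$, the function $h_B$ is at most $H$ on $A$ and has mean at least $H/(10\ell^2)$ on $A$.
\end{lemma}

\begin{proof}
For $A'\subset A_0$ let $\eta(A')$ be the maximum of $h_B(P)$ over triples $B$ and points $P$ in $A'$. Suppose that $|A'|>s$. Fix a triple $B$ in $A'$ and a point $P\notin A'$ of the orbit. For each $v\in S$ choose $R_v\in A'$ maximizing $\lambda^B_v(P,R_v)$, and then choose $R\in A'$ different from all the $R_v$. By (\ref{tri}) and (\ref{pf}),
\[\lambda_v^B(P,R)\leq\lambda_v^B(R,R_v)+O(1)\leq2\eta(A')+O(1)\qquad(v\in S).\]
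Summing over all places and using (\ref{good}), we get $h_B(P)\ll s(\eta(A')+\rho)$. The same bound is trivial for $P\in A'$, so it holds on the whole orbit. Applied to $Q_{-1}$ and $Q_{-1}^\circ$, together with (\ref{pf}) and (\ref{good}), it gives $2^L\rho\ll s(\eta(A')+\rho)$. The height of a cross-ratio is at most the sum of the heights of its four arguments, plus $O(1)$. We conclude that
\begin{equation}\label{eta}
\eta(A')\geq2^{L/2}\rho\qquad\text{and}\qquad\eta(A_0)\ll s\,\eta(A').
\end{equation}

Start from $A_0$. If for some triple $B$ in $A_j$ fewer than $|A_j|/\ell^2$ points of $A_j$ satisfy $h_B\geq\eta(A_j)/10$, remove those points to obtain $A_{j+1}$. Then $\eta(A_{j+1})\leq\frac4{10}\eta(A_j)+O(1)\leq\eta(A_j)/2$. In $O(\ell)$ steps only a proportion $O(1/\ell)$ of the points is removed, so (\ref{eta}) forces the process to stop within $O(\ell)$ steps. Take for $A$ the last set, and $H=\eta(A)$.
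\end{proof}

Fix such $A$ and $H$, and put $N=|A|$, so that $2s\leq N\leq s^2$. The \emph{size} of an integer vector or polynomial is the sum of the absolute values of its entries or coefficients. Let $M=\exp(s^{2\tau})$. A tuple $(y_1,\dots,y_k)\in K^k$ with $0\leq k\leq\tau$ is \emph{free} if it is not a zero of any non-zero integer polynomial of size at most $M$ and of degree at most $s$ in each variable. In particular its entries are distinct and different from $0$ and $1$.

\begin{oss}\label{cramer}\emph{Consider a homogeneous linear system in at most $10s(s+1)^\tau$ unknowns, with integer coefficients of absolute value at most $2^s$. By Cramer's rule, its space of solutions is spanned by integer vectors of size at most $M$. Also $t\ell\ll L\ell^{-9}$, and hence $\log M+\tau\rho\ll H$.}\end{oss}

\begin{lemma}\label{free}
Let $B$ be a triple in $A$, and let $y$ be a free tuple with fewer than $\tau$ entries. For all but at most $N\ell^{-8}$ points $P\in A$, the value $z_B(P)$ is finite and $(y,z_B(P))$ is free.
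\end{lemma}

\begin{proof}
Put $J=2(\tau+4)$. It suffices to show that each string contains at most $8\ell J$ exceptions other than $B_3$, because $1+8\ell Jn'\ll Nt\ell/L\ll N\ell^{-9}$.

Suppose that some string contains more. Its points $Q_i$ all have the same companion $Q_i^\circ$. Choose a coordinate $x$ vanishing at that companion, given by a $\p$-integral matrix over $K$ with unit determinant. Then $v_\p(x(Q_i))=a_i(\p)$ on the string. Since $\lceil\log_2(2s^5)\rceil\leq8\ell$, we can select $J$ exceptions whose coordinates $x_1,\dots,x_J$ satisfy
\begin{equation}\label{lac}
v_\p(x_1)\geq2^L,\qquad v_\p(x_{j+1})\geq2s^5v_\p(x_j).
\end{equation}

Write $z_B=(c_1x+c_2)/(c_3x+c_4)$ with $c_i\in K$, and put $y'=(y,c_1,\dots,c_4)$. The $j$-th exception is a zero of an integer polynomial $F_j(Y,Z)$ as in the definition of freeness, and $F_j(y,Z)\neq0$ because $y$ is free. Substitute the expression for $z_B$, treating the $c_i$ as variables, and clear denominators. This yields an integer polynomial $f_j(Y',X)$, of size at most $2^sM$ and of degree at most $s$ in each variable, with $f_j(y',X)\neq0$ and $f_j(y',x_j)=0$. Deleting leading terms in $X$ that vanish at $y'$, we may assume that its leading coefficient $\psi_j(Y')$ satisfies $\psi_j(y')\neq0$.

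For $0\leq e<s^5$, division by $f_j$ shows that $\psi_j^{s^5}X^e$ is congruent modulo $f_j$ to an integer polynomial $r_{j,e}(Y',X)$. It has degree less than $s$ in $X$, degree at most $s^6$ in each other variable, and size at most $(2^{s+1}M)^{s^5}$. The $s^{5J}$ products $\prod_{j=1}^Jr_{j,e_j}(Y',X_j)$ lie in a space of dimension at most
\[s^J(Js^6+1)^{J/2}\leq s^{9J/2}.\]
They therefore satisfy a non-trivial linear relation. By Cramer's rule its coefficients can be taken to be integers bounded by some $M'$ with $\log M'\leq\exp(O(t\ell))$. Evaluating at $(y',x_1,\dots,x_J)$ and dividing by $\prod_j\psi_j(y')^{s^5}$, we obtain the same relation among the numbers $x_1^{e_1}\cdots x_J^{e_J}$.

By (\ref{lac}), the valuations of any two of these numbers differ by at least $2^L$. A non-zero coefficient has valuation between $0$ and $D\log_2M'<2^L$. So the non-zero terms of the relation have distinct valuations, which is impossible.
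\end{proof}

Given a triple $B$ in $A$, a \emph{sample} is a sequence of at most $\tau$ independent, uniformly distributed points $P_i\in A$. We examine the indices in order. We \emph{retain} $i$ if $z_B(P_i)$ is finite and extends the values already retained to a free tuple, and otherwise we \emph{discard} it. The retained values form a free tuple. By Lemma \ref{free}, each index is discarded with probability at most $\ell^{-8}$.

For $y\in K\setminus\{0,1\}$ put $\sigma_v(y)=\max\{\lambda_v(y,0),\lambda_v(y,1),\lambda_v(y,\infty)\}$.

\begin{lemma}\label{roth}
Let $B$ be a triple in $A$, and let $(y_1,\dots,y_k)$ be a free tuple of elements of $z_B(A)$. Then
\[\sum_ih(y_i)\leq2\sqrt\ell\,\sum_{v\in S}\Big(\sum_i\sigma_v(y_i)^2\Big)^{1/2}+O(H).\]
\end{lemma}

\begin{proof}
By (\ref{tri}), two of the three numbers defining $\sigma_v(y_i)$ are $O(\varepsilon_v)$. Hence (\ref{pf}) and (\ref{good}) give
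\begin{equation}\label{three}
\sum_{v\in S}\sigma_v(y_i)=3h(y_i)+O(\rho).
\end{equation}
For $v\in S$ let $(f_{v,i},g_{v,i})$ be $(1,Y_i)$, $(1,Y_i-1)$ or $(Y_i,1)$, according as $\sigma_v(y_i)$ is attained at $0$, $1$ or $\infty$. The products $\prod_{i\notin I}f_{v,i}\prod_{i\in I}g_{v,i}$, for $I\subset\{1,\dots,k\}$, form a $\mathbb{Z}$-basis of the integer polynomials of degree at most $1$ in each variable. The coordinates of such a polynomial $F$ in this basis are sums of some of its coefficients. We require the coordinate indexed by $I$ to vanish whenever
\[\sum_{i\in I}\sigma_v(y_i)<G_v:=\frac12\sum_i\sigma_v(y_i)-\sqrt\ell\,\Big(\sum_i\sigma_v(y_i)^2\Big)^{1/2}.\]
By Hoeffding's inequality this imposes at most $2^ke^{-2\ell}=2^k/s^2$ conditions for each $v\in S$. By Remark \ref{cramer}, some $F\neq0$ of size at most $M$ satisfies them all, and $F(y)\neq0$ by freeness. Expanding $F$ in the basis attached to $v\in S$, we find
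\[\theta_v\log|F(y)|_v\leq\sum_i\theta_v\log\|y_i\|_v-G_v+O(\varepsilon_v\log M).\]
For $v\notin S$ the first term on the right is already an upper bound. The product formula now gives $\sum_{v\in S}G_v\leq\sum_ih(y_i)+O(\log M)$. Together with (\ref{three}) and Remark \ref{cramer}, this proves the lemma.
\end{proof}

Fix a triple $B^0$ in $A$ and write $\lambda_v^0=\lambda_v^{B^0}$. For $v\in S$ and $r\geq0$, join two distinct points of $A$ when $\lambda^0_v>r$ on that pair. The connected components with at least two points are the \emph{$(v,r)$-clusters}. The \emph{mass} of a cluster $C$ is $b_C=|C|/N$. For $P\neq P'$, the values of $r$ for which $P$ and $P'$ lie in a common $(v,r)$-cluster form an interval starting at $0$, possibly empty. Let $\lambda'_v(P,P')$ be its length. By (\ref{tri}) and (\ref{pf}),
\begin{equation}\label{ultra}
\lambda^0_v\leq\lambda_v'\leq\lambda^0_v+\varepsilon_v\log N,\qquad\sum_{v\in S}\lambda'_v(P,P')\leq3H.
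\end{equation}

\begin{lemma}\label{layer}
There are positive numbers $w\leq3H$, $b$ and $\beta\leq s^{-1/4}$, a set $T\subset S$, and for each $v\in T$ a family $\mathcal{C}_v$ of $(v,w)$-clusters, such that, with $\Lambda=3H/w\geq1$,
\begin{equation}\label{lay}
b\leq b_C\leq2b\quad(C\in\mathcal{C}_v),\qquad\beta\leq\sum_{C\in\mathcal{C}_v}b_C^2\leq2\beta,\qquad\Lambda\leq\ell^6|T|\beta.
\end{equation}
\end{lemma}

\begin{proof}
For a function $f$ of clusters put $\mathcal{I}(f)=\sum_{v\in S}\int_0^\infty\sum_Cf(C)\,dr$, where $C$ runs over the $(v,r)$-clusters. A cluster contains at least $|C|^2/2$ ordered pairs of distinct points, so (\ref{ultra}) gives $\mathcal{I}(b_C^2)\leq6H$. Call $C$ \emph{small} if $b_C\leq s^{-1/4}$, and let $\mathcal{I}_0$ be the contribution of the small clusters to $\mathcal{I}(b_C^2)$. We first show that
\begin{equation}\label{small}
\mathcal{I}_0\gg H\ell^{-5/2}.
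\end{equation}

Let $x$ be a cross-ratio of four distinct points of $A$. For a suitable ordering $R_1,\dots,R_4$ of them,
\begin{align*}
-\theta_v\log|x|_v&=\lambda_v^0(R_1,R_3)+\lambda_v^0(R_2,R_4)-\lambda_v^0(R_1,R_4)-\lambda_v^0(R_2,R_3)\\
&=\int_0^\infty\sum_C\big(1_C(R_1)-1_C(R_2)\big)\big(1_C(R_3)-1_C(R_4)\big)\,dr+O(\varepsilon_v\ell).
\end{align*}
A summand vanishes unless $C$ contains exactly two of the four points. If $P\in A$ is not in the triple $B$ and $y=z_B(P)$, then $y$ and $1-y$ are cross-ratios of $B_1,B_2,B_3,P$, and
\[\sigma_v(y)\leq\theta_v\max\big\{\big|\log|y|_v\big|,\big|\log|1-y|_v\big|\big\}+O(\varepsilon_v).\]

Choose a uniformly random triple $B$ in $A$, and then a sample $P_1,\dots,P_t$ relative to $B$. Let $\nu_C$ count the retained indices $i$ for which $C$ contains exactly two of $B_1,B_2,B_3,P_i$. By Lemma \ref{roth}, the last two displays and Minkowski's inequality,
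\begin{equation}\label{mink}
\sum_{i\text{ retained}}h_B(P_i)\leq2\sqrt\ell\;\mathcal{I}(\sqrt{\nu_C})+O(H).
\end{equation}
By Lemma \ref{heights}, the left side has expectation at least $tH(\ell^{-2}/10-\ell^{-8})$.

A cluster $C$ contains exactly one point of $B$ with probability at most $3b_C$, and then $\nu_C\leq|\{i\mid P_i\in C\}|$. It contains exactly two with probability at most $3b_C^2$, and then $\nu_C\leq t$. In all other cases $\nu_C=0$. Therefore
\[\E\sqrt{\nu_C}\leq3b_C\min\{tb_C,\sqrt{tb_C}\}+3b_C^2\sqrt t.\]
This is always at most $6tb_C^2$. If $C$ is not small, it is at most $6ts^{-1/24}b_C^2$, since then $tb_C\geq s^{1/12}$. Taking expectations in (\ref{mink}) gives $tH\ell^{-2}\ll t\sqrt\ell\,(\mathcal{I}_0+s^{-1/24}H)+H$, which proves (\ref{small}).

Let $\Pi(r)$ be the sum of $b_C^2$ over all $v\in S$ and all small $(v,r)$-clusters. Then $\Pi(r)\leq s$, and $\Pi(r)=0$ for $r>3H$. The range $r\leq H/s^2$ contributes at most $H/s$ to $\mathcal{I}_0=\int\Pi(r)\,dr$. Hence some $w\in[H/s^2,3H]$ satisfies $w\Pi(w)\gg H\ell^{-7/2}$.

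Sort the small $(v,w)$-clusters by mass into $O(\ell)$ dyadic ranges, and keep the range which contributes most to $\Pi(w)$. This defines $b$ and the families $\mathcal{C}_v$. The non-zero sums $\sum_{C\in\mathcal{C}_v}b_C^2$ lie in $[N^{-2},s^{-1/4}]$. Sorting the places in the same way by these sums, we obtain $T$ and $\beta$ with $|T|\beta\gg\Lambda\ell^{-11/2}$.
\end{proof}

For $v\in T$ put $\chi_v(P,P')=1$ if $P$ and $P'$ are distinct points of one member of $\mathcal{C}_v$, and $\chi_v(P,P')=0$ otherwise. By (\ref{ultra}),
\begin{equation}\label{mult}
\sum_{v\in T}\chi_v(P,P')\leq\Lambda\qquad\text{for all }P,P'\in A.
\end{equation}

\begin{lemma}\label{lll}
Let $\kappa\in\{2,9\}$, $\Delta\geq1$ and $T'\subset T$. Let $P_1,\dots,P_k\in A$ be points whose values $y_i=z_{B^0}(P_i)$ form a free tuple. Suppose that to each $v\in T'$ are assigned $\kappa$ disjoint pairs $\{i,j\}$ with $\chi_v(P_i,P_j)=1$, and that each index is used for at most $\Delta$ places. Then
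\[|T'|\ll\Lambda k\Delta^{1/\kappa}.\]
\end{lemma}

\begin{proof}
We may assume that $\Delta\leq s$. Put $\mu=\lfloor\frac s2(6\kappa\Delta)^{-1/\kappa}\rfloor$, so that $\mu\gg s\Delta^{-1/\kappa}$. Let $V$ be the space of polynomials in $\mathbb{Q}[Y_1,\dots,Y_k]$ of degree at most $s$ in each variable; it is a tensor product of $k$ factors. For $v\in T'$ let $W_v\subset V$ consist of the polynomials
\begin{equation}\label{ideal}
F=\sum_{\{i,j\}\text{ assigned to }v}(Y_i-Y_j)^\mu F_{v,i,j},
\end{equation}
where $F_{v,i,j}\in V$ has degree at most $s-\mu$ in each of $Y_i$ and $Y_j$.

In the two variables $Y_i,Y_j$, the multiples of $(Y_i-Y_j)^\mu$ have dimension $(s+1-\mu)^2$, hence relative codimension at most $2\mu/s$. The assigned pairs are disjoint, so $V/W_v$ is the tensor product of $\kappa$ such quotients and of the unused factors. Thus $W_v$ has relative codimension at most $(2\mu/s)^\kappa\leq1/(6\kappa\Delta)$. Its $2\kappa$ indices meet those of at most $2\kappa(\Delta-1)$ other places. By Theorem B, $\bigcap_vW_v\neq0$.

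Regard the identities (\ref{ideal}) as one linear system in the coefficients of $F$ and of all the $F_{v,i,j}$. By Remark \ref{cramer} it has an integer solution of size at most $M$ with $F\neq0$. Then $F(y)\neq0$. For an assigned pair, (\ref{ultra}) gives $\lambda_v(y_i,y_j)\geq w-\varepsilon_v\log N$. So for $v\in T'$
\[\theta_v\log|F(y)|_v\leq s\sum_i\theta_v\log\|y_i\|_v-\mu w+O(\varepsilon_v\log M).\]
At every other place the same bound holds without the term $-\mu w$. The product formula yields $\mu w|T'|\ll skH$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We show that some sample relative to $B^0$ violates Lemma \ref{lll}. With $P,P'$ independent and uniform in $A$, put for $v,v'\in T$
\[d_v(P)=\E_{P'}\chi_v(P,P'),\qquad\alpha_{vv'}=\E(\chi_v\chi_{v'}),\qquad\gamma_{vv'}=\E(d_vd_{v'}).\]
By (\ref{lay}) and (\ref{mult}) we have $\beta/2\leq\E\chi_v\leq2\beta$, $d_v\leq2b$, $b^2\leq2\beta$, and
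\begin{equation}\label{first}
\alpha_{vv'}\leq2\beta,\qquad\gamma_{vv}\leq4b\beta,\qquad\sum_{v'}(\alpha_{vv'}+\gamma_{vv'})\leq4\Lambda\beta.
\end{equation}
We also need the estimate
\begin{equation}\label{second}
\sum_{v'}\gamma_{vv'}^2\ll t\Lambda\beta^3.
\end{equation}
Since $d_{v'}\leq\sum_{C\in\mathcal{C}_{v'}}b_C1_C$, Cauchy's inequality gives $\gamma_{vv'}^2\leq2\beta\sum_{C\in\mathcal{C}_{v'}}(\E(d_v1_C))^2$. Sum over $v'$ and expand the squares. By (\ref{mult}), two distinct points lie together in at most $\Lambda$ of the clusters that occur. A single point lies in at most $2\Lambda/b$ of them, because each gives it at least $bN/2$ partners. Hence
\[\sum_{v'}\gamma_{vv'}^2\leq2\beta\Big(\Lambda(\E d_v)^2+\frac{2\Lambda}{bN}\gamma_{vv}\Big)\ll\Lambda\beta^2\Big(\beta+\frac1N\Big).\]
As $1/N\leq1/|T|\leq\ell^6\beta\leq t\beta$, this proves (\ref{second}).

Given two disjoint blocks of $u$ indices of a sample, let $X_v=\sum\chi_v(P_i,P_j)$, where $i$ runs over the first block and $j$ over the second. Separating the terms according to their common indices, we find
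\begin{equation}\label{mixed}
\E(X_vX_{v'})\leq u^2\alpha_{vv'}+2u^3\gamma_{vv'}+4u^4\beta^2.
\end{equation}
In particular, with $\xi=u^2\beta$,
\begin{equation}\label{moments}
\E X_v\geq\xi/2,\qquad\E X_v^2\ll\xi+\xi^{3/2}+\xi^2.
\end{equation}

\emph{Case $t^2\beta>1$.} Take a sample made of two blocks of $u=\lceil60/\sqrt\beta\rceil\leq60t$ indices, so that $\xi\geq3600$. Let $X_v^*$ be the part of $X_v$ in which both indices are retained. By (\ref{mult}) and (\ref{lay}),
\[\E\sum_{v\in T}(X_v-X_v^*)\leq2\ell^{-8}u^2\Lambda\leq|T|\xi/4.\]
Thus, if $v$ is also chosen uniformly in $T$, we have $\E X_v^*\geq\xi/4$ and $\E(X_v^*)^2\ll\xi^2$. By Cauchy's inequality, $X_v^*\geq\xi/8\geq450$ with probability $\gg1$. So for some sample this holds on a set $T'$ of $\gg|T|$ places.

For $v\in T'$, the graph defined by $\chi_v$ on the retained points is a disjoint union of complete graphs. If it had no nine disjoint edges, it would have at most $24$ non-isolated vertices, and so at most $276$ edges. We may therefore apply Lemma \ref{lll} with $\kappa=9$ and $\Delta=s$. It gives
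\[|T|\ll\Lambda us^{1/9}\ll\ell^6|T|\sqrt\beta\,s^{1/9}\leq\ell^6s^{-1/72}|T|,\]
which is false for large $s$.

\emph{Case $t^2\beta\leq1$.} Put $\omega=|T|t^3\beta^2$. From (\ref{lay}), $|T|\leq s$ and $t^3\geq s\ell^{21}$ we get
\begin{equation}\label{omega}
\omega\geq\ell^9\Lambda^2.
\end{equation}
Take a sample made of four blocks of $t$ indices. Define $X_v$ from the first two blocks, and $X_v'$ in the same way from the last two. Call $v$ \emph{active} if $X_vX_v'>0$. By (\ref{moments}) and Cauchy's inequality, $X_v>0$ with probability $\gg t^2\beta$. Since $X_v$ and $X_v'$ are independent, the expected number of active places is $\gg|T|t^4\beta^2=t\omega$.

Expand $\sum_vX_vX_v'$ as a sum over a place and four indices, and let $U_i$ be the sum of the terms which involve the index $i$. If $i$ is in the first block, then $U_i=\sum_vZ_vX_v'$, where $Z_v=\sum_j\chi_v(P_i,P_j)$ with $j$ in the second block. The $Z_v$ are independent of the $X'_v$, and $\E(Z_vZ_{v'})\leq t\alpha_{vv'}+t^2\gamma_{vv'}$. By (\ref{mixed}), (\ref{first}) and (\ref{second}),
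\begin{align*}
\E U_i^2&\ll\sum_{v,v'}\left(t^3\alpha_{vv'}^2+t^5\gamma_{vv'}^2+t^6\beta^2(\alpha_{vv'}+\gamma_{vv'})\right)\\
&\ll|T|\Lambda(t^3\beta^2+t^6\beta^3)=\Lambda\omega+\frac{\Lambda}{|T|\beta}\,\omega^2\ll\ell^6\omega^2.
\end{align*}
By symmetry this holds for every index.

Put $\Delta=\ell^7\omega$, and call $i$ \emph{bad} if it is discarded or if $U_i>\Delta$. Then
\[\E(U_i1_{i\text{ bad}})\leq(\ell^{-8}\,\E U_i^2)^{1/2}+\Delta^{-1}\E U_i^2\ll\omega/\ell.\]
Assign to each active place one pair counted by $X_v$ and one counted by $X'_v$. Let $T'$ be the set of active places whose pairs contain no bad index. At most $\sum_{i\text{ bad}}U_i$ active places are lost, and this sum has expectation $O(t\omega/\ell)$. Hence $|T'|\gg t\omega$ for some sample.

Every index used by $T'$ is retained, and is used for at most $\Delta$ places. Lemma \ref{lll} with $\kappa=2$ gives $t\omega\ll\Lambda t(\ell^7\omega)^{1/2}$, that is, $\omega\ll\ell^7\Lambda^2$. This contradicts (\ref{omega}) for large $s$.
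\end{proof}

We now return to $s=|S|$.

\begin{proof}[Proof of Theorem \ref{tail}]
Let $\p\notin S$ have norm $q$, and suppose that $m>q$. Two of the $q+2$ points $Q_{-m},\dots,Q_{-m+q+1}$ are congruent modulo $\p$. By Proposition \ref{local}(1) we get $a_{-m+q}(\p)>0$ and $a_{-1}(\p)>0$. Thus $n\leq q+1$ by Proposition \ref{local}(3). Proposition \ref{key}, applied with $\max\{s,s_0\}$ in place of $s$, gives the bound for $m-q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the period. If $\Phi$ has degree $1$ and $n\geq3$, then $\Phi$ has order $n$ in $\mathrm{PGL}_2(K)$. The ratio of its eigenvalues is then a primitive $n$-th root of unity of degree at most $2D$, so $n$ is bounded in terms of $D$.

Let $\Phi$ have degree at least $2$. Fix $0<\eta<1$ and put $X=n^{1-\eta}$. Suppose that $\p\notin S$ does not divide $n$ and that $\Np\leq X$. By Theorem A, $\Np\equiv1\pmod r$ for some divisor $r\geq n^\eta/2$ of $n$. At most $D$ prime ideals have a given norm, and $n$ has $O_\eta(n^{\eta/2})$ divisors. So there are $O_{D,\eta}(Xn^{-\eta/2})$ such primes. At most $D\log_2n$ primes divide $n$. All the remaining primes of norm at most $X$ belong to $S$, and the prime ideal theorem gives $s\geq(1-o(1))X/\log X$ as $n\to\infty$. Since $\eta$ is arbitrary, $n\ll_{K,\epsilon}s^{1+\epsilon}$.

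The prime ideal theorem also gives
\begin{equation}\label{q}
q\leq(1+o(1))\,s\log s\qquad(K\text{ fixed},\ s\to\infty),
\end{equation}
and so $q\ll_Ks\log2s$. If $m\leq q$, then $m+n\ll_Ks^{4/3}$ by the bound for the period. Otherwise Theorem \ref{tail} gives
\[m+n\ll s+q\,s^{1/3}(\log2s)^{17}\ll_Ks^{4/3}(\log2s)^{18}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
For the periods in question, Theorem \ref{tail} gives $m+n\leq q+O(s)$. The upper bounds follow from (\ref{q}), and from $q\leq p_s$ when $K=\mathbb{Q}$.

For the lower bounds put $p=p_{\lfloor s/D\rfloor}$. Choose $S$ of cardinality $s$ containing the archimedean places and all places above primes smaller than $p$. The non-zero differences of $0,1,\dots,p-1$ are $S$-units. Hence the polynomial $g$ of degree less than $p$ with $g(j)=\min\{j+1,p-1\}$ for $0\leq j<p$ has $S$-integral coefficients. The monic polynomial $g(z)+\prod_{j=0}^{p-1}(z-j)$ has good reduction outside $S$. Under it the orbit of $0$ has period $1$ and length $p\sim(s/D)\log s$. For $K=\mathbb{Q}$ this length is $p_s$.
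\end{proof}

\end{document}
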